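\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Nm}{\mathbf{N}}

\title{Families of Galois representations and the Fontaine-Mazur conjecture for varieties over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a totally real field, with points at every real place. We prove that a two-dimensional Barsotti-Tate representation of its fundamental group belongs to a compatible family, provided that it is finitely ramified and has cyclotomic determinant, odd residual characteristic and non-solvable geometric residual image. Nothing is assumed about the Frobenius traces: we prove that they generate a number field. If $X$ is a curve, of any genus, and some local monodromy is infinite, it follows that the representation comes from an abelian variety.
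\end{abstract}

\section{Existence of families}

Dieulefait [D] showed that a two-dimensional, odd, irreducible Barsotti-Tate representation of $G_\Q$, of odd residual characteristic, lies in a compatible family. For cyclotomic determinant, he deduced that it comes from an abelian variety if it has good reduction at $3$ and $\Q(\{a_p^2\})=\Q$. We obtain both conclusions over a new class of base fields, the function fields of varieties over totally real fields, with no condition at $3$ and no condition on the traces.

Throughout, $F$ is a totally real field and $X$ is a smooth, geometrically connected, quasi-projective variety over $F$ of positive dimension. We call $X$ \emph{real} if $X(F_v)\neq\emptyset$ for every real place $v$. Put $\Delta=\pi_1(X_{\overline F})$. Let $\cX$ be a smooth model of $X$ over $\cO_F[1/N]$; we enlarge $N$ whenever convenient. For a representation $\sigma$ of $\pi_1(\cX)$ and a closed point $z\in\cX$, let $a_z$ be the trace of the arithmetic Frobenius at $z$. If $k$ is a number field and $x\in X(k)$, the specialization $\sigma_x$ is the resulting representation of $G_k$. We write $\chi$ for the cyclotomic character. All representations are continuous.

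\begin{teo}\label{teo:fam}
Let $X$ be real, $q$ an odd prime, and $\sigma:\pi_1(\cX)\to\GL_2(\Qb_q)$ a representation such that:\\
1) $\det\sigma=\chi$;\\
2) the specializations $\sigma_x$ are de Rham above $q$ (for instance Barsotti-Tate), with Hodge-Tate weights $\{0,1\}$ at every embedding;\\
3) the geometric residual image $\bar\sigma(\Delta)$ is not solvable.\\
Then, after enlarging $N$, the traces $a_z$ generate a number field. Moreover, for every prime $\ell$ and every embedding $\iota:\Qb\to\Qb_\ell$ there are an integer $N_\iota$ and an irreducible representation
\[
\sigma_\iota:\pi_1(\cX[1/N_\iota])\to\GL_2(\Qb_\ell)
\]
with cyclotomic determinant and Frobenius traces $\iota(a_z)$.
\end{teo}

Remark: By [LZ], it suffices to check condition 2) at one closed point. No good reduction is required above $q$, and $X$ may be proper.\\

Remark: Over $\Q$, the Fontaine-Mazur conjecture for odd two-dimensional representations of regular weight has been completed by Pan and Zhang for $q$ odd ([P], [Z]). For $q=2$ see [Th] and [O], and for recent progress over totally real fields see [Th] and [DT]. We add nothing to those cases: modularity over number fields is an input here.\\

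Remark: Over function fields, the known results keep a hypothesis on the traces, as [D] does. Snowden and Tsimerman [ST] assume that $a_z\in\Q$. Krishnamoorthy, Yang and Zuo [KYZ] assume that the $a_z$ lie in one number field, and so does Shimizu [Sh] in his construction of families. Krishnamoorthy and Lam [KL] verify this hypothesis for a class of cohomologically rigid local systems. Each vertical fibre of $\cX$ is known to give a number field. The problem is to bound these fields as the fibre varies.\\

The proof is given in sections 3, 4 and 5. The main step is to show that $\Q(\{a_z^2\})$ is a number field. Following the plan used by Deligne [De2] over finite fields, we show that the traces at large primes are determined by those at smaller primes. His tool was the Riemann hypothesis on auxiliary curves. Ours is a large sieve argument, in the manner of Duke and Kowalski [DK], for Hilbert modular forms over varying fields. The family is then obtained by gluing, following ideas of Wiesend and Drinfeld ([Dr], see also [Sh]).

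\section{Fontaine-Mazur for Barsotti-Tate representations over function fields}

\begin{teo}\label{teo:abel}
Let $\sigma$ be as in theorem \ref{teo:fam}. Assume that it has infinite local monodromy along some boundary divisor of a smooth projective normal crossings compactification of $X$.\\
a) If $X$ is a curve, there is an abelian scheme $A$ over $X$ such that $\sigma$ is a direct summand of $T_q(A)\otimes\Qb_q$.\\
b) In any dimension, for every number field $k$ and every $x\in X(k)$, the representation $\sigma_x$ comes in the same way from an abelian variety over $k$.
\end{teo}

Proof: The main theorem of [KYZ] says the following. Take a geometrically irreducible lisse sheaf of rank two on a smooth affine curve over a number field. Assume that it has cyclotomic determinant, extends to an integral model, has all Frobenius traces in one number field, and has infinite monodromy at some point at infinity. Then it is a summand of the first cohomology of an abelian scheme over the curve. By theorem \ref{teo:fam} this applies to the dual of $\sigma$, which gives a).

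For b), choose over $k$ a smooth complete intersection curve through $x$ in the compactification, transversal to the boundary. It meets every boundary divisor. By the Lefschetz theorem, the geometric fundamental group of its open part surjects onto $\Delta$. So [KYZ] applies on this curve, and we specialize at $x$. $\Box$\\

Remark: One expects a) without condition 3), without reality, and without the hypothesis on local monodromy. We do not prove this. The first two hypotheses serve to make many specializations modular, and potential modularity would not be enough for our estimates. The third is the geometric counterpart of the discrete series hypothesis discussed in [D]. It is not needed for theorem \ref{teo:fam}.

\section{Vertical fibres and modular specializations}

Fix embeddings of $\Qb$ into $\mathbb{C}$ and $\Qb_q$. The letter $\gamma$ always denotes an element of $\mathrm{Gal}(\Qb/\Q)$. We write $\Ad$ for the three-dimensional adjoint representation and $\Nm$ for the norm. A two-dimensional representation is \emph{dense} if its image in $\PGL_2$ is Zariski dense. This property passes to open subgroups.

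\begin{lem}\label{lem:rig}
Let $r,r'$ be two-dimensional representations of a group $G$ with the same determinant. Let $G_0$ be a normal or open subgroup on which $r$ is dense. If $\Ad r\cong\Ad r'$ on $G_0$, then $r'\cong r\otimes\eta$ on $G$, with $\eta^2=1$.
\end{lem}

Proof: We may assume that $G_0$ is normal. Isomorphic orthogonal representations are conjugate in $\mathrm{O}_3=\{\pm1\}\times\PGL_2$. So, after conjugation, $r$ and $r'$ agree projectively on $G_0$. For $g\in G$, the element $r(g)^{-1}r'(g)$ of $\PGL_2$ then centralizes $r(G_0)$, and is therefore trivial. $\Box$\\

We take $N$ divisible by $2$, by the primes ramified in $F$, and by the finitely many primes dividing the order of the profinite group $\sigma(\pi_1(\cX))$, including $q$. We also arrange that $\cX$ has a smooth projective compactification with relative normal crossings boundary. By the specialization theorems of [SGA1, XIII], the restriction $\sigma_\fp$ of $\sigma$ to a fibre $\cX_\fp$ is tame and has geometric image $\sigma(\Delta)$. The Zariski closure of this image has semisimple identity component [De1, 1.3.9], so it is finite or $\SL_2$. It is irreducible by 3). If it were finite, $\sigma$ would be scalar on an open subgroup, contrary to 2). So it is $\SL_2$.

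We use the following results of Lafforgue ([L], for curves), Deligne [De2] and Drinfeld [Dr].
\begin{itemize}
\item The $a_z$, for $z\in\cX_\fp$, generate a number field. The numbers $\alpha_z^\gamma=\gamma(a_z)/\sqrt{\Nm z}$ are real and lie in $[-2,2]$. We write $\alpha_z$ when $\gamma=1$.
\item For $\fp\nmid\ell$ and $\iota:\Qb\to\Qb_\ell$, there is a companion $\sigma_{\fp,\iota}$ on $\cX_\fp$ with traces $\iota(a_z)$ and cyclotomic determinant. It is irreducible and tame.
\end{itemize}
The geometric monodromy group of a companion is again $\SL_2$. Otherwise it would be finite, and on a finite cover the traces would depend only on the degree of the point, which is false for $\sigma_\fp$. We write $\sigma_\fp^\gamma$ for the $q$-adic companion with traces $\gamma(a_z)$.

Put $E_\fp=\Q(\{a_z^2:z\in\cX_\fp\})$. By Cebotarev's theorem and lemma \ref{lem:rig},
\begin{equation}\label{eq:fix}
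\gamma\text{ fixes }E_\fp\iff\Ad\sigma_\fp^\gamma\cong\Ad\sigma_\fp\text{ geometrically}\iff\sigma_\fp^\gamma\cong\sigma_\fp\otimes\eta,\ \eta^2=1.
\end{equation}
The same lemma shows that $E_\fp$ does not change when we extend $F$ or replace $\cX$ by a finite \'etale cover.

\begin{lem}\label{lem:syl}
There is a real, geometrically connected, finite \'etale cover $X'\to X$ on which $\bar\sigma$ is geometrically irreducible and has as projective image a dihedral $2$-group. The permutation representation of $\Delta$ attached to this cover has exactly one constituent of dimension one.
\end{lem}

Proof: Let $G\supset G_0$ be the projective images of $\pi_1(X)$ and $\Delta$ under $\bar\sigma$. By Dickson's classification, each is $A_5$, or $\mathrm{PSL}_2$ or $\PGL_2$ of a field of odd order at least $5$. So $G$ has a simple normal subgroup of index at most $2$, contained in $G_0$.

Let $S$ be a Sylow $2$-subgroup of $G$, and $X'$ the cover with fibre $G/S$. It is geometrically connected because $G_0S=G$, and real because its degree is odd. Both $S$ and $S\cap G_0$ are dihedral of order at least $4$. They act irreducibly, since a reducible subgroup of $\PGL_2(\overline{\mathbb{F}}_q)$ of order prime to $q$ is cyclic. Finally, $G_0^{\rm ab}$ is a $2$-group, so a character of $G_0$ trivial on $S\cap G_0$ is trivial. $\Box$

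\begin{lem}\label{lem:mod}
Let $X'$ be as above, with geometric fundamental group $\Delta'$. Let $k$ be totally real, and let $x\in X'(k)$ satisfy $\bar\sigma_x(G_k)\supset\bar\sigma(\Delta')$. Then $\sigma_x$ is attached to a Hilbert cusp form of parallel weight $2$ and trivial character. The exponents of its level are bounded in terms of $\sigma$ and $[k:\Q]$.
\end{lem}

Proof: The representation $\bar\sigma_x$ is dihedral and totally odd, so it is modular, by theta series. It is irreducible on $G_{k(\zeta_q)}$, which is the kernel of its determinant. We apply the lifting theorem of Kisin, Gee, Barnet-Lamb and Geraghty, in the form of [BD, Th\'eor\`eme 3.2.2]. It implies that, for $q$ odd, a finitely ramified representation of $G_k$ with determinant $\chi$, de Rham of weights $\{0,1\}$, is modular if its reduction is modular, has solvable image, and is irreducible on $G_{k(\zeta_q)}$.

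By local-global compatibility (see [Sk] for the places above $q$), the level is the conductor of the Weil-Deligne representations of $\sigma_x$. In each of them, inertia acts through a finite subgroup of $\SL_2$. Its traces lie in a fixed finite extension of $\Q_q$, one over which $\sigma$ is defined, so its order is bounded. The ramification breaks of an extension of bounded degree of $k_v^{\rm nr}$ are bounded in terms of that degree and $[k:\Q]$. This bounds the exponents. $\Box$\\

The Hecke eigenvalues of this form can be conjugated by any $\gamma$, and the result is a form of the same weight and level. So $\sigma_x$ has a companion $\sigma_{x,\iota}$ for every $\iota$. We again write $\sigma_x^\gamma$ for the $q$-adic ones.

\begin{lem}\label{lem:mb}
Let $\mathcal{Y}$ be a model of a real variety $Y$, and $U$ an open normal subgroup of $\pi_1(\mathcal{Y})$. Let $z_1,\dots,z_n$ be closed points of $\mathcal{Y}$ in distinct fibres. Then there are a totally real field $k$ and a point $x\in Y(k)$ such that:\\
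i) $G_k\to\pi_1(\mathcal{Y})/U$ is surjective;\\
ii) for each $i$, the point $x$ reduces to $z_i$ at a place of $k$ with the same residue field as $z_i$.
\end{lem}

Proof: By Cebotarev's theorem, we can add points in further fibres whose Frobenii meet every conjugacy class of $\pi_1(\mathcal{Y})/U$. Then ii) implies i), since no proper subgroup of a finite group meets every class.

Moret-Bailly's theorem [MB] takes, for finitely many places $v$, a finite Galois extension $L_v/F_v$ and a non-empty Galois-stable open set $\Omega_v\subset Y(L_v)$. It gives a closed point of $Y$ all of whose $\overline{F}_v$-points lie in $\Omega_v$. At real places we take $\Omega_v=Y(F_v)$. At the place below $z_i$, we take $L_v$ unramified with the residue field of $z_i$, and $\Omega_v$ the set of points reducing to $z_i$. $\Box$

\section{The field generated by the squares of the traces}

\begin{teo}\label{teo:sq}
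Under the hypotheses of theorem \ref{teo:fam}, $E=\Q(\{a_z^2\})$ is a number field.
\end{teo}

Proof: Each $E_\fp$ is a number field, so we may discard finitely many fibres.\\

\emph{Step 1: reductions.} By Bertini's theorem and weak approximation, $X$ contains a real curve, a general linear section, whose geometric fundamental group surjects onto $\Delta$. In almost every fibre it then surjects on tame geometric fundamental groups. By (\ref{eq:fix}), the curve has the same fields $E_\fp$. So we assume that $X$ is a curve.

After a totally real extension of $F$ (lemma \ref{lem:mb}), $X$ has a rational point, and $\pi_1(X)=\Delta\rtimes G_F$. Let $\Delta^{(2)}$ be the intersection of the kernels of the quadratic characters of $\Delta$. The cover defined by $\Delta^{(2)}\rtimes G_F$ has a rational point, so it is real, and it satisfies 3). Every character $\eta$ in (\ref{eq:fix}) becomes geometrically trivial on it. We pass to this cover and then to the one given by lemma \ref{lem:syl}, and call the result $X$. Now lemma \ref{lem:mod} applies to $X$ itself. Also, if $\gamma$ fixes $E_\fr$, there is a sign $\varepsilon_\fr$ such that
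\begin{equation}\label{eq:sign}
\alpha_z^\gamma=\varepsilon_\fr\alpha_z\qquad\text{for all }z\in\cX(\mathbb{F}_\fr).
\end{equation}

It suffices to find $P_0$ such that the following cannot happen:
\begin{quote}
$(*)$\quad $P=\Nm\fp\geq P_0$, and $\gamma$ fixes $E_\fr$ whenever $\Nm\fr<P$, but does not fix $E_\fp$.
\end{quote}
Indeed, $E$ is then generated by the $E_\fr$ with $\Nm\fr<P_0$. So we assume $(*)$, with $P$ large. All implied constants below are independent of $\fp$ and $\gamma$.\\

\emph{Step 2: a family of totally real divisors.} By lemma \ref{lem:mb}, $X$ has infinitely many totally real closed points. Take a sum of distinct ones whose degree $d$ exceeds twice the genus. It is the divisor of a section $s_0$ of a very ample line bundle $L$ on the completed curve.

Choose a free $\cO_F$-lattice $\Lambda$ in $H^0(L)$. After enlarging $N$, we may assume that for every $\fr\nmid N$ the bundle is very ample modulo $\fr$, with space of sections $\Lambda/\fr\Lambda$. We may also choose a polynomial $\delta$ on $\Lambda$, non-zero modulo each such $\fr$, with this property: where $N\delta(s)$ is invertible, the zero scheme of $s$ is finite \'etale of degree $d$ and lies in $\cX$.

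Let $\Omega\subset\Lambda\otimes_{\mathbb{Z}}\mathbb{R}$ be a box around $s_0$, so small that its elements have $d$ distinct real zeros at each real place. Put
\[
H=P^3,\qquad \cF=\Lambda\cap H\Omega .
\]
Modulo any ideal of norm at most $P^2$, the set $\cF$ is equidistributed with relative error $O(1/P)$. If $s\in\cF$ and $\delta(s)\neq0$, its zero scheme is the spectrum of a totally real $F$-algebra $k_s$. When $k_s$ is a field, let $\sigma_s$ be the corresponding specialization.

Call $s$ \emph{generic} if $\delta(s)\neq0$, $k_s$ is a field, and the image of $\sigma_s$ contains $\sigma(\Delta)$. Call a pair $(s,t)$ of generic sections generic if $k_{st}=k_s\otimes_Fk_t$ is a field and
\[
(\sigma_s\oplus\sigma_t)(G_{k_{st}})\supset\sigma(\Delta)\times\sigma(\Delta).
\]
We claim that the proportion of non-generic elements in $\cF$, or in $\cF^2$, is $O(H^{-1/2}\log H)$.

To see this, consider $I=\{(s,x):\delta(s)\neq0,\ s(x)=0\}$, a finite \'etale cover of $\{\delta\neq0\}$. It is dense and open in a vector bundle over $X$, so its geometric fundamental group surjects onto $\Delta$. Push forward $\sigma$ and the constant sheaf from $I$. By Hilbert's irreducibility theorem for $q$-adic Lie groups [Se, 10.6], the monodromy group of their sum is preserved by specialization outside a thin set. Outside this set, $s$ is generic. The same argument on $I\times I$ treats pairs. The claim follows from Cohen's bound for integral points in thin sets [Se, 13.1].

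For generic $s$, lemma \ref{lem:mod} provides $\sigma_s^\gamma$. Say that $s$ is \emph{moved} if it is generic and $\Ad\sigma_s^\gamma\not\cong\Ad\sigma_s$.\\

\emph{Step 3: local averages.} For a function $f$ on $\cX(\mathbb{F}_\fr)$, put
\[
f[s]=\sum_{z\in\cX(\mathbb{F}_\fr),\ s(z)=0}f(z)\quad\text{if }\fr\nmid\delta(s),\qquad f[s]=0\quad\text{otherwise.}
\]
This depends only on $s$ modulo $\fr$. The hyperplanes $s(z)=0$ are distinct, so at most $\deg\delta$ of them lie in $\{\delta=0\}$. On each of the others, $\delta$ vanishes at a proportion $O(1/\Nm\fr)$ of the points. Hence, if $f=O(1)$, the mean of $f[s]$ over $\Lambda/\fr\Lambda$ is
\begin{equation}\label{eq:mean}
\frac1{\Nm\fr}\sum_zf(z)+O\Big(\frac1{\Nm\fr}\Big).
\end{equation}
We also use Deligne's estimate [De1]. For a tame lisse sheaf on $\cX_\fr$ of bounded rank, pure of weight zero and without geometrically trivial constituent, the sum of the traces over $\cX(\mathbb{F}_\fr)$ is $O(\sqrt{\Nm\fr})$.

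First take $\fr=\fp$ and $f(z)=(\alpha_z^2-(\alpha_z^\gamma)^2)^2$. This is the square of the difference of the traces of $\Ad\sigma_\fp$ and $\Ad\sigma_\fp^\gamma$. These sheaves are geometrically irreducible, and not geometrically isomorphic by (\ref{eq:fix}). So the mean of $f[s]$ over $\cF$ is $2+O(P^{-1/2})$. But $0\leq f[s]\leq16d$, and $f[s]=0$ if $s$ is generic and not moved. Therefore \emph{a proportion at least $1/(16d)$ of $\cF$ is moved}.

Next put $b_s(\fr)=f[s]$ for $f(z)=\alpha_z\alpha_z^\gamma$, so that $|b_s(\fr)|\leq4d$. Let $\cR$ be the set of primes with $P/2\leq\Nm\fr<P$. We have $|\cR|\gg P/\log P$. By (\ref{eq:sign}) and (\ref{eq:mean}), for $\fr\in\cR$ the mean of $\varepsilon_\fr b_s(\fr)$ over $\cF$ is $1+O(P^{-1/2})$. For two distinct primes the covariance is $O(1/P)$, by equidistribution. By Chebyshev's inequality, all but a proportion $o(1)$ of $\cF$ satisfy
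\begin{equation}\label{eq:large}
\sum_{\fr\in\cR}\varepsilon_\fr b_s(\fr)\geq|\cR|/2 .
\end{equation}
We shall show that this is impossible for so many moved sections.\\

\emph{Step 4: many distinct cusp forms.} The moved sections satisfying (\ref{eq:large}) form a proportion $\gg1$ of $\cF$. Join two of them if they are not a generic pair. By Step 2 and Tur\'an's theorem, this graph has an independent set of size $\gg H^{1/2}/\log H$, which is at least $2P$. We work inside this set.

Let $s\neq t$ belong to it. By lemma \ref{lem:mod}, the restriction of $\sigma_s$ to $G_{k_{st}}$ comes from a cuspidal representation $\pi_{s,t}$ of $\GL_2$ over $k_{st}$. It is not dihedral, since $\sigma_s$ is dense. Neither is its conjugate $\pi_{s,t}^\gamma$. They are not twists of each other, by lemma \ref{lem:rig}, because $s$ is moved. Under exactly these conditions, Ramakrishnan [R, Theorem M] shows that the functorial product
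\[
\Pi_{s,t}=\pi_{s,t}\boxtimes\pi_{s,t}^\gamma
\]
is a cuspidal representation of $\GL_4$, with the local factors of the tensor product. It is self-dual, with trivial central character.

For each $s$ there is at most one $t$ with $\Pi_{s,t}\cong\Pi_{t,s}$. Indeed, taking exterior squares of the Galois representations, such an isomorphism gives
\[
\Ad\sigma_s\oplus\Ad\sigma_s^\gamma\cong\Ad\sigma_t\oplus\Ad\sigma_t^\gamma\quad\text{on }G_{k_{st}}.
\]
As $(s,t)$ is generic, $\Ad\sigma_s$ and $\Ad\sigma_t$ are not isomorphic on any open subgroup. So $\Ad\sigma_s\cong\Ad\sigma_t^\gamma$ on $G_{k_{st}}$. If this also held for some $t'\neq t$, then $\Ad\sigma_t^\gamma$ and $\Ad\sigma_{t'}^\gamma$ would agree on an open subgroup. Applying $\gamma^{-1}$ to the Frobenius traces, so would $\Ad\sigma_t$ and $\Ad\sigma_{t'}$. This is impossible, as $(t,t')$ is generic.

Discarding at most half of the sections, we obtain a set $\cM$ of $P$ moved sections. They satisfy (\ref{eq:large}), are pairwise generic, and have $\Pi_{s,t}\not\cong\Pi_{t,s}$ for all $s\neq t$.\\

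\emph{Step 5: almost orthogonality.} Put $b_s(\fr)=0$ for $\fr\mid N$. Extend $b_s$ to a multiplicative function supported on the squarefree ideals of $\cO_F$. For $Z\geq1$ set
\[
K(s,t)=\sum_\fn b_s(\fn)b_t(\fn)e^{-\Nm\fn/Z}.
\]
The bound $|b_s(\fr)|\leq 4d$ gives $K(s,s)\ll_\epsilon Z^{1+\epsilon}$. We claim that there is an integer $B>0$, independent of $\fp$ and $\gamma$, such that
\begin{equation}\label{eq:orth}
K(s,t)\ll P^BZ^{3/4}\qquad(s\neq t\text{ in }\cM).
\end{equation}

The Rankin-Selberg function $L(u)=L(u,\Pi_{s,t}\times\Pi_{t,s})$ is entire, by Step 4. The field $k_{st}$ has fixed degree. This field and the four Hilbert forms involved are unramified outside $N\delta(s)\delta(t)$, whose norm is $P^{O(1)}$. So the discriminant and, by lemma \ref{lem:mod}, the levels have norm $P^{O(1)}$. By the bound for conductors of pairs [BH], the conductor of $L(u)$ is $P^{O(1)}$ too. Its archimedean factors are fixed. The functional equation and the Phragm\'en-Lindel\"of principle [IK, Chapter 5] give
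\[
L(u)\ll\big(P\,(2+|\mathrm{Im}\,u|)\big)^{O(1)}\qquad(3/4\leq\mathrm{Re}\,u\leq2).
\]

Let $\fr\nmid N\delta(s)\delta(t)$. The places of $k_{st}$ of degree one over $\fr$ correspond to the pairs $(z,z')$ of $\mathbb{F}_\fr$-rational zeros of $s$ and $t$. At such a place the coefficient of $L$ is $\alpha_z\alpha_z^\gamma\alpha_{z'}\alpha_{z'}^\gamma$. These coefficients add up to $b_s(\fr)b_t(\fr)$. All Satake parameters above $\fr$ have absolute value $1$. Therefore
\[
\sum_\fn b_s(\fn)b_t(\fn)\Nm\fn^{-u}=L(u)\prod_\fr G_\fr(u),
\]
where, for $\mathrm{Re}\,u\geq3/4$, we have $G_\fr(u)=1+O(\Nm\fr^{-3/2})$ at these primes. At the remaining primes $G_\fr$ is an inverse Euler factor, of size $\Nm\fr^{O(1)}$. So the product is holomorphic and bounded by $P^{O(1)}$ in this half plane. Multiply by $\Gamma(u)Z^u$, integrate on $\mathrm{Re}\,u=2$, and move the line to $\mathrm{Re}\,u=3/4$. This proves (\ref{eq:orth}).\\

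\emph{Step 6: the contradiction.} Put $h=4B+4$ and $Z=P^h$. Let $\mathcal{N}$ be the set of products of $h$ distinct primes of $\cR$, and extend $\varepsilon$ multiplicatively. Raise (\ref{eq:large}) to the power $h$. The terms with a repeated prime contribute $O(|\cR|^{h-1})$. Summing over $\cM$, we get
\[
\sum_{\fn\in\mathcal{N}}\varepsilon_\fn\sum_{s\in\cM}b_s(\fn)\gg P\,|\cR|^h .
\]
The set $\mathcal{N}$ has at most $|\cR|^h$ elements, all of norm at most $Z$, and the $b_s$ are real. By the Cauchy-Schwarz inequality and Step 5, with $\epsilon=1/(2h)$,
\[
P^2|\cR|^h\ll\sum_{s,t\in\cM}K(s,t)\ll P^{3/2}Z+P^{2+B}Z^{3/4}\ll P^{3/2}Z .
\]
Since $|\cR|^h\gg Z(\log P)^{-h}$, this gives $P^{1/2}\ll(\log P)^h$, which is false for large $P$. $\Box$

\section{Construction of the family}

We now prove theorem \ref{teo:fam}. We return to the original $F$ and $X$. Let $\cX'\to\cX$ be the cover of lemma \ref{lem:syl}.

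Fix $\iota:\Qb\to\Qb_\ell$. An $\ell$-adic field has finitely many quadratic extensions. So, by theorem \ref{teo:sq}, all the $\iota(a_z)$ lie in one finite extension of $\Q_\ell$. Let $\cO$ be the ring of integers of the compositum of its quadratic extensions, and $\varpi$ a uniformizer. Every $\sigma_{\fp,\iota}$ and every $\sigma_{x,\iota}$ can be realized over $\cO$.

By lemma \ref{lem:mb}, there is a point $x_0\in X'(k_0)$ to which lemma \ref{lem:mod} applies. Let $\mathbb{L}$ be the set of primes dividing $\ell\,|\GL_2(\cO/\varpi)|$. Choose a multiple $N_\iota$ of $N$, divisible by these primes, with the following properties: $B_0=\mathrm{Spec}\,\cO_{k_0}[1/N_\iota]$ is \'etale over $\cO_F$, the point $x_0$ extends to $B_0$, and the Hilbert form of $\sigma_{x_0}$ is unramified on $B_0$. Invert $N_\iota$ everywhere, and put $G=\pi_1(\cX')$.

\begin{lem}\label{lem:triv}
For each $n$ there is an open normal subgroup $U_n\subset G$ with the following property. If $x\in X'(k)$ is as in lemma \ref{lem:mod}, then $\tr\sigma_{x,\iota}(g)$ modulo $\varpi^n$ depends only on the image of $g\in G_k$ in $G/U_n$.
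\end{lem}

Proof: All congruences in this proof are modulo $\varpi^{2n}$. By [SGA1, XIII, 4.3 and 4.4], the section $x_0$ exhibits $(\Delta')^{\mathbb{L}}\rtimes\pi_1(B_0)$ as a quotient of $\pi_1(\cX'\times B_0)$. Here $(\Delta')^{\mathbb{L}}$ is the maximal pro-$\mathbb{L}$ quotient, and it is also the pro-$\mathbb{L}$ fundamental group of every geometric fibre. It is finitely generated. So the kernels of its homomorphisms to $\GL_2(\cO/\varpi^{2n})$ intersect in an open characteristic subgroup $D_n$.

Let $K_n\subset\pi_1(B_0)$ be the kernel of $\sigma_{x_0,\iota}$ modulo $\varpi^{2n}$. Let $\mathcal{Y}_n$ and $B_n$ be the covers defined by $D_n\rtimes K_n$ and by $K_n$. The map $\mathcal{Y}_n\to B_n$ has geometrically connected fibres, and a section above $x_0$.

On each fibre, the reduction of $\sigma_{\fp,\iota}$ modulo $\varpi^{2n}$ is geometrically constant. Its Frobenius polynomial at any point with values in a finite field can therefore be computed on the section. There it agrees with that of $\sigma_{x_0,\iota}$, so it is congruent to $(T-1)^2$. Let $U_n$ be an open normal subgroup of $G$ contained in $\pi_1(\mathcal{Y}_n)$. By Cebotarev's theorem, if $g\in G_k$ maps into $U_n$, then $\sigma_{x,\iota}(g)$ has trace $\equiv2$ and determinant $\equiv1$.

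For invertible $2\times2$ matrices we have the Fricke identity
\[
\det(ab)\big(\tr(aba^{-1}b^{-1})+2\big)=\det(b)\tr(a)^2+\det(a)\tr(b)^2+\tr(ab)^2-\tr(a)\tr(b)\tr(ab).
\]
Take $a=\sigma_{x,\iota}(g)$ with $g$ as above, and any $b$ in the image of $\sigma_{x,\iota}$. The commutator also has trace $\equiv2$, as $U_n$ is normal. We obtain $(\tr(ab)-\tr(b))^2\equiv0$, which proves the lemma. $\Box$\\

\emph{Gluing on $\cX'$.} Shrink $U_n$ so that it lies in the kernel of $\bar\sigma$. Lemma \ref{lem:mod} then applies to every totally real point for which $G_k\to G/U_n$ is surjective.

Let $z,z'\in\cX'$ have the same Frobenius class in $G/U_n$. If they lie in different fibres, lemma \ref{lem:mb} gives such a point passing through both. So $\iota(a_z)\equiv\iota(a_{z'})\pmod{\varpi^n}$, by lemma \ref{lem:triv}. If they lie in the same fibre, we compare both with a point of the same class in another fibre.

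Hence $z\mapsto\iota(a_z)$ extends to a continuous class function $\theta:G\to\cO$. For any point $x$ as above, $\theta$ pulls back to $\tr\sigma_{x,\iota}$, by Cebotarev's theorem. Since such points surject onto $G/U_n$, the function $\theta$ satisfies the identities of a two-dimensional pseudo-character modulo every $\varpi^n$. By [Ta, Theorem 1], it is the trace of a semisimple representation $W'$ of $G$. Its restriction to each $\cX'_\fp$ is isomorphic to that of $\sigma_{\fp,\iota}$, which is irreducible and has the same traces.\\

\emph{Descent to $\cX$.} Let $W=\Ind W'$ be the induced representation of $\pi_1(\cX)$. Its restriction to $\cX_\fp$ is $\sigma_{\fp,\iota}\otimes\Ind1$. The first factor has geometric monodromy group $\SL_2$, and the second has finite image. So, geometrically, this restriction is the sum of the irreducible representations $\sigma_{\fp,\iota}\otimes\tau$, where $\tau$ runs through the constituents of $\Ind1$. By lemma \ref{lem:syl}, exactly one summand has dimension two.

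The order of the image of $W$ is prime to $\fp$. So $W(\Delta)$ is the geometric image on $\cX_\fp$, and $W$ has a unique two-dimensional $\Delta$-stable subspace. By uniqueness, it is stable under $\pi_1(\cX)$. The resulting representation $\sigma_\iota$ restricts to $\sigma_{\fp,\iota}$ on every fibre, as required.\\

\emph{The field of traces.} Apply the construction with $\ell=q$ to all the embeddings given by elements $\gamma\in\mathrm{Gal}(\Qb/E)$. One ring $\cO$ and one integer $N'=N_\iota$ serve for all of them. The representations $\sigma_\gamma$ so obtained satisfy $\Ad\sigma_\gamma\cong\Ad\sigma$. By lemma \ref{lem:rig}, each is a twist of $\sigma$ by an element of the finite group $H^1(\cX[1/N'],\mathbb{Z}/2)$. So the function $z\mapsto a_z$ on $\cX[1/N']$ has a finite orbit under $\mathrm{Gal}(\Qb/E)$. Its values therefore generate a number field. This completes the proof of theorem \ref{teo:fam}. $\Box$

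\section{Bibliography}

\noindent
[BD] Breuil, C., Diamond, F., {\it Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014)

\medskip\noindent
[BH] Bushnell, C., Henniart, G., {\it An upper bound on conductors for pairs}, J. Number Theory {\bf 65} (1997)

\medskip\noindent
[D] Dieulefait, L., {\it Existence of families of Galois representations and new cases of the Fontaine-Mazur conjecture}, J. Reine Angew. Math. {\bf 577} (2004)

\medskip\noindent
[De1] Deligne, P., {\it La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980)

\medskip\noindent
[De2] Deligne, P., {\it Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. {\bf 12} (2012)

\medskip\noindent
[DK] Duke, W., Kowalski, E., {\it A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. {\bf 139} (2000)

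\medskip\noindent
[Dr] Drinfeld, V., {\it On a conjecture of Deligne}, Mosc. Math. J. {\bf 12} (2012)

\medskip\noindent
[DT] Dotto, A., Thorne, J., {\it On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764

\medskip\noindent
[IK] Iwaniec, H., Kowalski, E., {\it Analytic Number Theory}, AMS (2004)

\medskip\noindent
[KL] Krishnamoorthy, R., Lam, Y. H. J., {\it Frobenius trace fields of cohomologically rigid local systems}, preprint (2023)

\medskip\noindent
[KYZ] Krishnamoorthy, R., Yang, J., Zuo, K., {\it Constructing abelian varieties from rank 2 Galois representations}, Compos. Math. {\bf 160} (2024)

\medskip\noindent
[L] Lafforgue, L., {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002)

\medskip\noindent
[LZ] Liu, R., Zhu, X., {\it Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}, Invent. Math. {\bf 207} (2017)

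\medskip\noindent
[MB] Moret-Bailly, L., {\it Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 22} (1989)

\medskip\noindent
[O] OpenAI, {\it Fontaine-Mazur modularity at the prime 2}, preprint (2026), github.com/openai/math

\medskip\noindent
[P] Pan, L., {\it The Fontaine-Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. {\bf 35} (2022)

\medskip\noindent
[R] Ramakrishnan, D., {\it Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. {\bf 152} (2000)

\medskip\noindent
[Se] Serre, J.-P., {\it Lectures on the Mordell-Weil Theorem}, Vieweg (1989)

\medskip\noindent
[SGA1] Grothendieck, A., {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224} (1971)

\medskip\noindent
[Sh] Shimizu, K., {\it Existence of compatible systems of lisse sheaves on arithmetic schemes}, Algebra Number Theory {\bf 11} (2017)

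\medskip\noindent
[Sk] Skinner, C., {\it A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. {\bf 14} (2009)

\medskip\noindent
[ST] Snowden, A., Tsimerman, J., {\it Constructing elliptic curves from Galois representations}, Compos. Math. {\bf 154} (2018)

\medskip\noindent
[Ta] Taylor, R., {\it Galois representations associated to Siegel modular forms of low weight}, Duke Math. J. {\bf 63} (1991)

\medskip\noindent
[Th] Thorne, J., {\it Towards the Fontaine-Mazur conjecture for $\GL_2$}, arXiv:2608.07186

\medskip\noindent
[Z] Zhang, X., {\it On the Fontaine-Mazur conjecture for $p=3$}, arXiv:2412.06812

\end{document}
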